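\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\MM}{\mathbb M}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\pr}{\mathbf p}
\newcommand{\f}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Asymptotic behaviour of convolution powers and heat kernels on
connected Lie groups. The case of NB groups.}
\author{Claude}
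\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Key words and phrases:} Local limit theorem, Lie groups, heat
kernel, mass loss, asymptotic profiles, cones.\\
{\bf Mathematical Subject Classification 2020:} 60B15, 22E30, 35K08, 35B40.

\begin{abstract}
We prove the local limit theorem on every connected Lie group of Varopoulos'
class NB. The convolution powers of a continuous, rapidly decaying probability
density, divided by $\rho^n n^{-\nu}$, converge to a positive function, and we
identify $\rho$ and $\nu$. We assume neither symmetry nor centering of the
density, and the group may be non-amenable and non-unimodular. The result also
holds for heat kernels of sub-Laplacians with drift, and the class of groups is
optimal. The proof regards the region in which the group expands as an
absorbing hole, and matches the behaviour far from the hole with the behaviour
near it.
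\end{abstract}

\section{Introduction}

Our subject is the discrete heat equation
\begin{equation}\label{eq:heat}
u_{n+1}(g)=u_n*\phi\,(g)=\int_G u_n(y)\phi(y^{-1}g)\,dy
\end{equation}
on a connected Lie group $G$, with left Haar measure $dy$ and word length
$|\cdot|$. The function $\phi$ is a continuous probability density, and we
write $\mu=\phi\,dg$. We call $\phi$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\sup_G e^{A|g|}\phi(g)<\infty\ \text{ for all }A>0,\qquad
\phi^{*n}(e)>0\ \text{ for some }n\ge1 .
\end{equation}
The \emph{local limit problem} asks for a normalization under which the
fundamental solution $\phi^{*n}$ has a nonzero limit; see the survey \cite{Br}.

The answer is known for several families. Bougerol \cite{B81} treated
semisimple groups with finite centre, and Alexopoulos \cite{Al} groups of
polynomial growth. For nilpotent groups, \cite{BB} also covers singular
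measures. Among solvable groups of exponential growth, Bougerol \cite{B83}
treated special measures coming from symmetric spaces. Le Page and Peign\'e
\cite{LP97,LP99} treated $\R^d\rtimes\R_+^*$ and some related groups, under
structural hypotheses on $\mu$.

The general picture is due to Varopoulos \cite{V96,V21}. Let $\f q$ be the
radical of the Lie algebra $\f g$, and let $\f k+\f a+\f n$ be an Iwasawa
decomposition of a Levi factor. The group is of \emph{class NB} if $0$ is not in
the convex hull of the nonzero real parts of the roots of the solvable algebra
$\f r=\f q+\f a+\f n$. Otherwise it is of \emph{class B}. For symmetric $\mu$,
he showed that the exponential decay of $\phi^{*n}(e)$ is corrected by a factor
of type $e^{-cn^{1/3}}$ in class B, and by a power of $n$ in class NB. He also
related that power to the Dirichlet problem in a cone; see \cite{V99}. These
results are upper and lower bounds. To our knowledge, the existence of the
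limit on a general NB group has remained open. The class contains all the
families above, and also the identity components of the triangular groups, of
the full affine groups $\R^d\rtimes GL_d(\R)$, and of all parabolic subgroups of
semisimple groups.

Our main result settles the problem in the whole class. It is proved in Section
\ref{sec:G}; see Theorem \ref{thm:final}, which also gives $\rho$ and $\nu$.

\begin{theorem}\label{thm:intro}
Let $G$ be a connected Lie group of class NB and let $\phi$ be admissible. There
are $\rho\in(0,1]$, $\nu\ge0$ and a continuous function $\psi>0$ such that
\begin{equation}\label{eq:main}
\lim_{n\to\infty}\rho^{-n}n^{\nu}\phi^{*n}(g)=\psi(g)
\qquad\text{uniformly on compact subsets of }G.
\end{equation}
\end{theorem}

The statement is false on every group of class B (Theorem \ref{thm:opt}). We do
not address the exact asymptotics in that class, nor singular measures.

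The compactness step of the proof follows the study of the heat equation outside a
hole by Dom\'inguez-de-Tena and Rodr\'iguez-Bernal \cite{DR}. In their work, a
harmonic profile $\Phi$ measures the mass that is not absorbed. Rescaling and
compactness describe this mass far from the hole, and matching produces a second
factor $\Phi$ near the hole. Equation \eqref{eq:heat} has no boundary, but it
hides a hole. It can be reduced to a walk on a group $U\rtimes H$, with $H$ of
polynomial growth. Mass that enters deep into the region where $H$ expands some
direction of $U$ is dispersed in $U$, and almost none of it returns. In Section
\ref{sec:H} we make this region absorbing and prove analogous results in $H$, with
time reversal in place of the barriers of \cite{DR}. In Section \ref{sec:P} we
restore $U$ and let the hole recede to infinity.

Several other ideas are borrowed. The reduction to a cocompact amenable subgroup
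and the role of the cone are those of \cite{V96}. The profile of a Euclidean
walk in a cone is due to Denisov and Wachtel \cite{DW15,DW19}, who also used
time reversal to obtain local probabilities; see \cite{PPS} for nonlattice
walks. That only the two ends of a path contribute to the component in $U$ was
exploited in rank one in \cite{LP97}. We also use regeneration as in \cite{NeN},
and the entropy argument of \cite{EK,BDKY}.

Section \ref{sec:prel} contains the reductions. The algebraic lemma and the
results we quote are in the appendices. The letters $c,C$ stand for positive
constants whose values may vary.

\section{Notation and preliminary results}\label{sec:prel}

\subsection{The group}

From now on $G$ is of class NB. A \emph{character} is a continuous homomorphism
into $\R$. Let $P\subset G$ be the inverse image of the minimal parabolic
subgroup of the adjoint group of $\f g/\f q$ determined by $\f a+\f n$. It is
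closed and cocompact, and $P=G$ if $G$ is amenable. The next lemma is proved in
Appendix \ref{app:alg}.

\begin{lemma}\label{lem:str}
We have $P=U\rtimes H$, where $U$ is simply connected and nilpotent, and $H$ is
compactly generated and of polynomial growth. All characters of $P$ vanish on
$U$. There are nonzero characters $\alpha_1,\dots,\alpha_r$ and a decomposition
$\f u=\bigoplus\f u_i$ into nonzero $H$-invariant subspaces such that:
\begin{enumerate}
\item for $h\in H$, the eigenvalues of $\Ad h|_{\f u_i}$ have modulus
$e^{\alpha_i(h)}$, and $\|\Ad h|_{\f u_i}\|\le C(1+|h|)^Ce^{\alpha_i(h)}$;
\item $\pi=-(\alpha_1,\dots,\alpha_r)$ maps $H$ and its identity component onto
the same subspace of $\R^r$, and the cone $\Gamma=\pi(H)\cap(0,\infty)^r$ is
nonempty.
\end{enumerate}
\end{lemma}

Fix a compact symmetric generating neighbourhood $\Omega$ of $e$ in $H$. The
word lengths of $H$, $P$ and $G$ are comparable on their common domains. Since
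$U$ is a group of unipotent matrices,
\begin{equation}\label{eq:prod}
|\log(u_1\cdots u_m)|\le C(s+s^C),\qquad s=\sum_j|\log u_j|,\quad u_j\in U,
\end{equation}
with $C$ independent of $m$. In particular, for $R\geq1$,
\begin{equation}\label{eq:ball}
|uh|\le R\quad\Longrightarrow\quad |h|\le CR,\quad|\log u|\le e^{CR}.
\end{equation}

By Theorem \ref{thm:los} there is a proper homomorphism
$h\mapsto(\xi(h),\kappa(h))$, with cocompact image, from $H$ to $\NN\rtimes K$.
Here $\NN$ is simply connected and nilpotent, and $K$ is compact. We may assume
that $\kappa(H)$ is dense in $K$. In exponential coordinates
$\NN=\bigoplus V_i$, where the $V_i$ are $K$-invariant complements in the lower
central series, with $K$-invariant Euclidean norms. Put
\[
\|y\|=\max_i|y^{(i)}|^{1/i},\qquad \delta_sy=(s^iy^{(i)})_i,\qquad
D=\sum_i i\dim V_i .
\]
By \cite{Gu}, $1+|h|\asymp1+\|\xi(h)\|$, the group $H$ is unimodular, and its
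balls have volume $\asymp R^D$. As $s\to\infty$, the product
$\delta_{1/s}(\delta_sy\,\delta_sy')$ converges locally uniformly to a graded
group law $y\star y'$.

We shall need one more coordinate to record time. Let $\hat H=H\times\Z$ and
$\hat\NN=\NN\times\R$, where $\R$ is added to the first layer and $K$ acts
trivially on it. Given $\bar t\in\R$, the rescaling maps are
\[
J_m(h,t)=\delta_{1/\sqrt m}\big(\xi(h),\,t-m\bar t\,\big).
\]
With a suitable normalization of Lebesgue measure,
\begin{equation}\label{eq:haar}
m^{-\frac{D+1}2}\int_{\hat H}F(J_mz)\,dz\longrightarrow\int_{\hat\NN}F,
\qquad F\in C_c(\hat\NN).
\end{equation}
Indeed, the action $h\cdot y=\xi(h)\,\kappa(h)(y)$ on $\NN$ is proper, cocompact
and measure preserving. Hence there is $0\le\omega\in C_c(\NN)$ with
$\int_H\omega(h^{-1}\cdot y)\,dh=1$ for all $y$. For $F\in C_c(\NN)$,
\[
s^D\!\int_\NN F=\iint F(\delta_{1/s}(h\cdot y))\,\omega(y)\,dy\,dh
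=\Big(\int\omega\Big)\int_HF(\delta_{1/s}\xi(h))\,dh+o(s^D).
\]
The time coordinate only adds a Riemann sum.

\subsection{Reduction to a centred walk on $P$}

Choose a relatively compact Borel set $\Sigma\ni e$ such that every $g\in G$ is
uniquely of the form $pb$, with $p=\pr(g)\in P$ and $b\in\Sigma$. We extend each
character $\chi$ of $P$ to $G$ as $\chi\circ\pr$. By left invariance,
$dg=dp\,\lambda(db)$, where $dp$ is a left Haar measure of $P$ and $\lambda$ is
a probability. Define
\[
k(b,b')(p)=\phi(b^{-1}pb'),\qquad
k^{(n+1)}(b,b')=\int_\Sigma k^{(n)}(b,b'')*k(b'',b')\,\lambda(db''),
\]
with $k^{(1)}=k$. Then $k^{(n)}(b,b')(p)=\phi^{*n}(b^{-1}pb')$.

Consider the product of two independent variables, the first uniform on a
compact neighbourhood of $e$ in $U$ and the second uniform on $\Omega^2$. Let
$\sigma$ be a positive multiple of its density on $P$. We assume for the moment
that the multiple can be chosen so that
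\begin{equation}\label{eq:doeb}
k(b,b')\ge2\sigma\qquad\text{for all }b,b'\in\Sigma .
\end{equation}
This holds as soon as $\phi>0$ on a certain compact set, which does not depend
on $\phi$. The assumption will be removed in Section \ref{sec:G}.

Put $k_0=k-\sigma\geq\sigma$. Let $A_t$ and $B_t$ be the measures on $G$ whose
densities at $pb'$ are
\[
k_0^{(t)}(e,b')(p)\qquad\text{and}\qquad
\int_\Sigma\big(\sigma*k_0^{(t-1)}(b,b')\big)(p)\,\lambda(db).
\]
By convention $A_0$ is the Dirac mass at $e$, and $B_1$ has density $\sigma(p)$.
Let $\mu_t=\pr_*B_t$. Expanding $(k_0+\sigma)^{(n)}$ we find
\begin{equation}\label{eq:ren}
\mu^{*n}=A_n+\sum(\pr_*A_j)*\mu_{t_1}*\dots*\mu_{t_m}*B_l ,
\end{equation}
where the sum is over $j,m\ge0$ and $t_i,l\ge1$ with $j+t_1+\dots+t_m+l=n$.

\begin{proposition}\label{prop:tilt}
The limit $\Lambda(\chi)=\lim_n\frac1n\log\int e^\chi d\mu^{*n}$ exists and is
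smooth on the finite-dimensional space of characters of $P$. It has a unique
minimum point $\chi_0$. If $\rho=e^{\Lambda(\chi_0)}$, then
$\rho^{-t}e^{\chi_0(g)}\mu_t(dg)$ is a probability on $P\times\{1,2,\dots\}$.
Let $(g,t)$ have this law, let $\gamma$ be the component of $g$ in $H$, and put
$\bar t=\EE t$. Then:
\begin{enumerate}
\item for some $\delta>0$,
$\int e^{\chi_0+\delta|\cdot|}\,d(A_j+B_j)\le C\rho^je^{-\delta j}$; in
particular $t+|g|$ has an exponential moment;
\item $\EE\chi(g)=0$ and $\EE\chi(g)^2=\bar t\,\Lambda''(\chi_0)[\chi,\chi]$ for
every character $\chi$;
\item $g=\eta g'$, where $\eta$ is independent of $(g',t)$ and is uniform on a
compact neighbourhood of $e$ in $U$;
\item $(\gamma,t)$ has a density $q$ on $\hat H$ with $q(h,j)\le C\,\PP(t=j)$,
and $q\ge c$ on $\Omega^2\times\{1,2,3\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\chi$. By \eqref{eq:adm} and \eqref{eq:doeb}, the kernel
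$\int e^\chi k_0(b,b')\,dp$ on $\Sigma$ lies between two positive constants.
The total masses of its iterates are therefore multiplicative up to a constant
factor. By Fekete's lemma, its $j$-th iterate is uniformly comparable to
$\rho_0^j$ for some $\rho_0=\rho_0(\chi)>0$. Inserting the weight
$e^{\delta|p|}$, with $\delta\le1$, multiplies the kernel by at most
$1+C\delta$. Thus
\[
\int e^\chi d\mu_j\asymp\rho_0^j,\qquad
\int e^{\chi+\delta|\pr(\cdot)|}d(A_j+B_j)\le C(1+C\delta)^j\rho_0^j .
\]
It follows that there is a unique $\rho(\chi)>\rho_0$ such that
\begin{equation}\label{eq:one}
\sum_{j\geq1}\rho(\chi)^{-j}\int e^\chi d\mu_j=1 .
\end{equation}
The series converges near $(\chi,\rho(\chi))$, so $\rho(\cdot)$ is smooth by the
implicit function theorem. From \eqref{eq:ren} and the renewal theorem,
$\int e^\chi d\mu^{*n}\asymp\rho(\chi)^n$. Hence $\Lambda=\log\rho(\cdot)$, and
this function is convex.

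Since $\rho(\chi)\ge\int e^\chi\sigma=c\int_{\Omega^2}\cosh\chi$ tends to
infinity with $\chi$, the minimum is attained. The bounds above give (i), and
differentiating \eqref{eq:one} gives (ii). Multiplication by $e^{\chi_0}$
respects convolutions on $P$, and $\sigma$ is a left factor of each $\mu_j$.
This gives (iii) and the upper bound in (iv). The lower bound follows from
$\mu_j\ge\sigma^{*j}$. Finally, (ii) and (iv) show that $\Lambda''(\chi_0)$ is
positive definite, so the minimum point is unique.
\end{proof}

Let $(g_j,t_j)$ be independent copies of $(g,t)$. Write $g_j=u_j\gamma_j$ with
$u_j\in U$ and $\gamma_j\in H$, and put
\[
Y_m=g_1\cdots g_m,\quad h_m=\gamma_1\cdots\gamma_m,\quad
T_m=\sum_{j\le m}t_j,\quad Z_m=(h_m,T_m),\quad S_m=\pi(h_m).
\]
We also set $L_m=|h_m|+|T_m-m\bar t|$. A check, as in $\check Z_m$, refers to
the reversed walk on $\hat H$. Its steps are $(\gamma_j^{-1},-t_j)$, and for it
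$\bar t$ is replaced by $-\bar t$.

\subsection{The walk without the hole}

The following invariance principle is of a classical type, see \cite{Ra}. We
prove it in the form that we need.

\begin{lemma}\label{lem:clt}
Let $\xi_m=(\xi(h_m),T_m-m\bar t)$.
\begin{enumerate}
\item $\EE L_m^\theta\le C_\theta m^{\theta/2}$ for all $\theta\ge1$.
\item The processes $s\mapsto\delta_{1/\sqrt m}\,\xi_{\lfloor ms\rfloor}$
converge in law to a continuous process $\Xi$, whose first layer is a
nondegenerate Brownian motion. The law of $\Xi$ is $K$-invariant, and its
support consists of all continuous paths from the origin.
\item $\pi=\ell\circ\xi$ for a $K$-invariant linear map $\ell$ that depends only
on the component in $V_1$.
\end{enumerate}
Parts {\rm(i)} and {\rm(ii)} also hold for the reversed walk.
\end{lemma}

\begin{proof}
\textbf{Step 1:} We centre the first layer. The projection of $\xi(h)^{(1)}$ on
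the $K$-fixed vectors is a homomorphism, so its mean at $h=\gamma$ is zero. On
the orthogonal complement $I-\EE\kappa(\gamma)$ is invertible. Indeed, by strict
convexity a vector in its kernel is fixed by $\kappa(\Omega)$, and hence by $K$.
Conjugating the homomorphism by $y\in\NN$ adds $(\kappa(h)-I)y^{(1)}$ to
$\xi(h)^{(1)}$. It multiplies $\xi(h)$ on both sides by bounded elements, so it
does not affect the statement. We may thus assume $\EE\,\xi(\gamma)^{(1)}=0$.

\textbf{Step 2:} We have $\xi_j=\xi_{j-1}\zeta_j$, where
$\zeta_j=\kappa(h_{j-1})(\xi(\gamma_j),t_j-\bar t)$. The conditional moments of
$\zeta_j$ are uniformly bounded, and the $\zeta_j^{(1)}$ are martingale
differences. The walk $\kappa(h_j)$ is almost surely equidistributed in $K$.
By the martingale invariance principle, $(\xi^{(1)},S)$ converges after
rescaling to a Brownian motion $(W,W')$. Likewise, for any polynomial $\mathsf b$,
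the averages $m^{-1}\sum_{j\le ms}\mathsf b(\zeta_j)$ converge to a constant
times $s$. These constants and the covariance are averages over $K$.

By the Campbell--Hausdorff formula, each coordinate of
$\xi_j^{(i)}-\xi_{j-1}^{(i)}$ is a sum of products
$\mathsf a(\xi_{j-1})\mathsf b(\zeta_j)$ of monomials of weighted degrees
$a\ge0$ and $b\ge1$, with $a+b\le i$. We use induction on $i$. The maximum of
the partial sums of such a term, up to time $m$, has $L^\theta$ norm
$O(m^{(a+1)/2})$ if $b=1$, by Burkholder's inequality. If $b\ge2$ the norm is
$O(m^{(a+2)/2})$. Both are $O(m^{i/2})$, which closes the induction and proves
(i).

After rescaling, only $(a,b)=(i-1,1)$ and $(i-2,2)$ remain. The integrators are
then $L^2$-bounded martingales or have bounded expected variation. The
convergence theorem for stochastic integrals \cite[Theorem 2.2]{KP}, applied
layer by layer, gives a limit $\Xi$ made of iterated integrals of $W$ and time.
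Replacing $\xi_j$ by its image under a fixed element of $K$ does not change the
averages over $K$. So the law of $(\Xi,W')$ is invariant under the action of $K$
on $\Xi$.

\textbf{Step 3:} Suppose that a linear form vanishes on $W$. By Proposition
\ref{prop:tilt} (iv), it does not involve time and it vanishes on
$K\xi(\Omega)^{(1)}$. It then vanishes on $\xi(H)^{(1)}$, and it is zero by
cocompactness. Thus $W$ is nondegenerate.

By $K$-invariance, $\Xi$ has independent stationary increments for $\star$. By
Hunt's theorem its generator is $\sum X_i^2+X_0$, with left-invariant fields.
The $X_i$, $i\geq1$, span the first layer modulo commutators, so they generate
the Lie algebra. By Chow's theorem their integral curves can be concatenated to
approximate any path, and the drift can be corrected by running such curves at
high speed. The support theorem \cite{SV} completes the proof of (ii). The same
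arguments apply to the reversed walk.

\textbf{Step 4:} Write $W'=\ell(W)+W''$, with $\ell$ linear and $W''$
independent of $W$. The map $\ell$ is $K$-invariant because the covariance is.
From $|S_m|\le C(1+\|\xi_m\|)$ we get $|W'_1|\le C\|\Xi_1\|$. Since $\Xi$ is a
function of $W$ and $W''$ is Gaussian, this forces $W''=0$. The centred random
walk $S_m-\ell(\xi_m)$ therefore has zero variance. By Proposition
\ref{prop:tilt} (iv), $\ell$ does not involve time, and the homomorphisms $\pi$
and $\ell\circ\xi$ agree on $\Omega$.
\end{proof}

Let $q_m=q^{*m}$ be the density of $Z_m$. The next estimates will provide
compactness, as the derivative estimates do in \cite{DR}.

\begin{lemma}\label{lem:reg}
For $m\ge1$ and $z\in\hat H$,
\[
\|q_m\|_\infty\le Cm^{-\frac{D+1}2},\qquad
\|q_m(\cdot\,z)-q_m\|_1\le C\,\frac{|z|}{\sqrt m}.
\]
\end{lemma}

\begin{proof}
The first bound is Theorem \ref{thm:vsc}, applied to the law of $(\gamma,t-2)$.
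It shows that the entropy $\mathcal H_m=-\int q_m\log q_m$ is at least
$\frac{D+1}2\log m-C$. Compare $q_m$ with the density proportional to
$e^{-(|h|+|t-m\bar t|)/\sqrt m}$. Jensen's inequality and Lemma \ref{lem:clt}
(i) then give $\mathcal H_m\le\frac{D+1}2\log m+C$. Moreover,
\[
\mathcal H_{m+1}-\mathcal H_m
=\int\mathrm{KL}\big(q_m(\cdot\,y^{-1})\,\big\|\,q_{m+1}\big)\,q(y)\,dy,
\]
where $\mathrm{KL}$ is the relative entropy. This quantity is nonincreasing in
$m$, because left convolution by $q$ does not increase relative entropy. Since
$\mathcal H_{2m}-\mathcal H_m\le C$, it is at most $C/m$. By Pinsker's
inequality and Proposition \ref{prop:tilt} (iv),
\[
\int_{\Omega^2\times\{1,2,3\}}\|q_m(\cdot\,y^{-1})-q_{m+1}\|_1\,dy
\le\frac C{\sqrt m}.
\]
Now $\|q_m(\cdot\,z^{-1})-q_m\|_1
=\|q_m(\cdot\,(zy)^{-1})-q_m(\cdot\,y^{-1})\|_1$ for all $y$. Averaging over
$y\in\Omega\times\{2\}$ proves the second bound for
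$z\in\Omega\times\{-1,0,1\}$. The general case follows from the triangle
inequality.
\end{proof}

\section{Asymptotic behaviour in $H$ with an absorbing hole}\label{sec:H}

For $x\in\Gamma$, the \emph{hole} is the set $\{h:x+\pi(h)\notin\Gamma\}$. The
walk is absorbed at the time
\[
\tau_x=\min\{m:x+S_m\notin\Gamma\}.
\]
Give $\pi(H)$ the Euclidean structure in which $S_1$ has identity covariance.
Let $w$ be the positive harmonic function in $\Gamma$ that vanishes on
$\partial\Gamma$, and let $\beta$ be its degree of homogeneity. The support of
$S_1$ contains the neighbourhood $\pi(\Omega)$ of $0$. So Theorem \ref{thm:dw}
provides positive \emph{asymptotic profiles} $\Phi$ and $\check\Phi$ for $S$ and
$\check S$, which we extend by zero outside $\Gamma$. Put
$\CC=\{y\in\hat\NN:\ell(y)\in\Gamma\}$. If $r=0$ there is no hole, and we take
$\beta=0$, $\Phi=\check\Phi=1$ and $\CC=\hat\NN$.

The density $q^x_m$ of $Z_m$ on $\{\tau_x>m\}$ is defined at every point by
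convolving with $q$ and restricting to $\{x+\pi\in\Gamma\}$, $m$ times. If
$z=(h,t)$ and $x'=x+\pi(h)\in\Gamma$, unimodularity gives
\begin{equation}\label{eq:rev}
q_m^x(z)=\check q_m^{\,x'}(z^{-1}),\qquad
q_m^x(z)=\EE\big[q_{m-j}^x(z\check Z_j);\ \check\tau_{x'}>j\big],
\quad 0\le j<m .
\end{equation}
We begin by estimating the loss of mass.

\begin{lemma}\label{lem:mass}
Let $\theta\ge\beta+1$. For both walks, all $x\in\Gamma$ and all $m\ge1$,
\[
\PP(\tau_x>m)\le C(1+|x|)^\beta m^{-\frac\beta2},\qquad
\EE[L_m^\theta;\tau_x>m]\le C_\theta(1+|x|)^\beta m^{\frac{\theta-\beta}2},
\]
\[
\|q_m^x\|_\infty\le C(1+|x|)^\beta m^{-\frac{D+1+\beta}2}.
\]
\end{lemma}

\begin{proof}
Fix $x_0$ such that the closed unit ball around $x_0$ lies in $\Gamma$. If
$j\ge|x|^2$, then $\sqrt j(x_0+\Gamma)\subset x+\Gamma$. A walk started in
$x+\Gamma$ survives at least as long as the one started at $x$. If also
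$j\ge j_0$, Theorem \ref{thm:dw} yields
\[
Cm^{-\beta/2}\ge\PP(\tau_{x_0}>j+m)\ge cj^{-\beta/2}\,\PP(\tau_x>m).
\]
This is the first bound. Next let $a_m=\EE[L_m^\theta;\tau_x>m]^{1/\theta}$.
Split the walk at $\lfloor m/2\rfloor$ and ignore absorption afterwards. By
Lemma \ref{lem:clt} (i),
\[
a_m\le a_{\lfloor m/2\rfloor}
+C(1+|x|)^{\beta/\theta}m^{\frac12-\frac\beta{2\theta}} .
\]
Summing a geometric series gives the second bound. The same splitting and Lemma
\ref{lem:reg} give the third.
\end{proof}

\begin{theorem}[{\bf Far field}]\label{thm:far}
There is a finite $K$-invariant measure $\Theta$ on $\CC$, which charges every
nonempty open subset of $\CC$, such that for all $x\in\Gamma$
\begin{equation}\label{eq:weak}
m^{\beta/2}\,\PP(J_mZ_m\in\cdot\,,\ \tau_x>m)\longrightarrow\Phi(x)\,\Theta
\qquad\text{weakly}.
\end{equation}
The same holds for the reversed walk, with a measure $\check\Theta$. Moreover,
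$\Theta$ has a bounded continuous density $f$ on $\CC$, and
\begin{equation}\label{eq:far}
m^{\frac{D+1+\beta}2}q_m^x(z_m)\longrightarrow\Phi(x)f(y)
\qquad\text{whenever }J_mz_m\to y\in\CC .
\end{equation}
\end{theorem}

\begin{proof}
In this proof constants may depend on $x$.

\textbf{Step 1:} The measures in \eqref{eq:weak} are bounded and tight, by Lemma
\ref{lem:mass}. Fix $F\in C_c(\hat\NN)$ and $0<\varepsilon<1/2$. Put
$j=\lfloor\varepsilon m\rfloor$ and $\xi'=\xi_j^{-1}\xi_m$. By the Markov
property and Lemma \ref{lem:mass}, for large $m$,
\[
m^{\beta/2}\,\EE\Big[\frac{\|\xi_j\|}{\sqrt m};\tau_x>m\Big]
\le\frac C{\sqrt m}\,\EE\big[(1+L_j)^{\beta+1};\tau_x>j\big]
\le C\sqrt\varepsilon .
\]
So, in $m^{\beta/2}\EE[F(\delta_{1/\sqrt m}\xi_m);\tau_x>m]$, we may replace
$\xi_m$ by $\xi'$ with an error whose upper limit in $m$ vanishes as
$\varepsilon\to0$.

After this replacement, apply Theorem \ref{thm:dw} to the first $j$ steps and
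Lemma \ref{lem:clt} to the others. The rotation $\kappa(h_j)$ has no effect,
since $K$ is compact and the limit law is $K$-invariant. The boundary of the
survival event is null, since a Brownian motion that touches a wall of $\Gamma$
crosses it. We obtain the limit $\Phi(x)\Theta_\varepsilon(F)$, where
\[
\Theta_\varepsilon(F)=\varepsilon^{-\frac\beta2}\int_\Gamma w(y)
e^{-\frac{|y|^2}2}\,\EE\big[F(\Xi_{1-\varepsilon});\
\sqrt\varepsilon y+\ell(\Xi_s)\in\Gamma\text{ for }s\le1-\varepsilon\big]dy .
\]
Consequently $\Theta_\varepsilon(F)$ is Cauchy as $\varepsilon\to0$, and
\eqref{eq:weak} holds. The limit $\Theta$ is $K$-invariant and independent of
$x$. It is carried by $\CC$, because its image under $\ell$ is
$w(y)e^{-|y|^2/2}dy$ on $\Gamma$.

\textbf{Step 2:} Take $y_0\in\CC$ in the support of $\Theta$, and any
$y_1\in\CC$. Join $\delta_{1/\sqrt2}\,y_0$ to $y_1$ by a segment in the open
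convex set $\CC$. With probability at least $cm^{-\beta/2}$, the rescaled walk
survives for $\lfloor m/2\rfloor$ steps and arrives close to the first endpoint.
By Lemma \ref{lem:clt} (ii), it then follows the segment closely with
probability at least $c$. Hence $y_1$ is in the support of $\Theta$. Steps 1 and
2 apply equally to the reversed walk.

\textbf{Step 3:} The functions $f_m=m^{(D+1+\beta)/2}q_m^x$ are uniformly
bounded. Let $J_mz_m\to y$ and $J_mz'_m\to y'$, where $\ell(y)$ and $\ell(y')$
lie in $\Gamma$ at distance more than $a>0$ from $\partial\Gamma$. Use
\eqref{eq:rev} with $j=\lfloor\varepsilon m\rfloor$. By Kolmogorov's inequality,
dropping the condition $\check\tau_{x'}>j$ changes $f_m(z_m)$ and $f_m(z_m')$ by
at most $C\varepsilon/a^2$. What remains is a multiple of $q_{m-j}^x*q_j$, to
which Lemma \ref{lem:reg} applies. Since
$|z_m^{-1}z_m'|\le C\sqrt m\,(\|y^{-1}\star y'\|+o(1))$, we get
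\begin{equation}\label{eq:equi}
\limsup_m|f_m(z_m)-f_m(z_m')|
\le C\Big(\frac\varepsilon{a^2}+\frac{\|y^{-1}\star y'\|}{\sqrt\varepsilon}\Big).
\end{equation}
Now test \eqref{eq:weak} with a function $F\ge0$ of integral one supported near
$y$. By \eqref{eq:haar} and \eqref{eq:equi},
$\limsup_m|f_m(z_m)-\Phi(x)\Theta(F)|$ tends to zero as the support shrinks to
$y$, locally uniformly in $y\in\CC$. This gives the density $f$ and proves
\eqref{eq:far}.
\end{proof}

We now match the far field with the region at bounded distance from the origin.
Put
\[
\nu=\frac D2+\beta,\qquad Q_n^x(h)=\sum_{m\geq1}q_m^x(h,n).
\]

\begin{theorem}[{\bf Near field}]\label{thm:near}
There are $C,c_0>0$ such that, whenever $x$ and $x'=x+\pi(h)$ belong to
$\Gamma$,
\begin{equation}\label{eq:bound}
n^\nu Q_n^x(h)\le C(1+|x|)^\beta(1+|x'|)^\beta,\qquad n\ge1,
\end{equation}
\begin{equation}\label{eq:near}
\lim_{n\to\infty}n^\nu Q_n^x(h)=c_0\,\Phi(x)\check\Phi(x').
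\end{equation}
\end{theorem}

\begin{proof}
Only $m\le n$ contributes to $Q_n^x$. By Proposition \ref{prop:tilt} we have
$q_m(h,n)\le C\,\PP(T_m=n)$ and
\begin{equation}\label{eq:ld}
\sum_{m<n/(2\bar t)}\PP(T_m=n)\le Ce^{-cn}.
\end{equation}
So it suffices to consider large $n$ and $n/(2\bar t)\le m\le n$. Put
$s_{m,n}=(n-m\bar t)/\sqrt m$.

Divide the $m$ steps into four almost equal blocks. We keep the absorption only
in the first block and, reversed as in \eqref{eq:rev}, in the fourth. In at
least one block, the increment of $T$ deviates from its mean by
$|s_{m,n}|\sqrt m/4$ or more. For each choice of that block, bound the density
of a different middle block by $Cm^{-(D+1)/2}$, and integrate over the other
three. Lemmas \ref{lem:clt} (i) and \ref{lem:mass}, together with Chebyshev's
inequality, give
\begin{equation}\label{eq:dom}
m^{\nu+\frac12}q_m^x(h,n)
\le C\,\frac{(1+|x|)^\beta(1+|x'|)^\beta}{1+s_{m,n}^2}.
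\end{equation}
Summing in $m$ proves \eqref{eq:bound}.

Suppose now that $s_{m,n}\to s$. Use \eqref{eq:rev} with $z=(h,n)$ and
$j=\lfloor m/2\rfloor$. If $\check J_j\check z_j\to y$, then
$J_{m-j}(z\check z_j)\to\kappa(h)y+(0,\sqrt2\,s)$. We apply \eqref{eq:far} to
the integrand, which is uniformly bounded after normalization, and
\eqref{eq:weak} to the reversed walk. Since $\check\Theta$ is $K$-invariant and
carried by $\CC$,
\[
m^{\nu+\frac12}q_m^x(h,n)\to\Phi(x)\check\Phi(x')\,\vartheta(s),\qquad
\vartheta(s)=2^{\nu+\frac12}\int_\CC f\big(y+(0,\sqrt2\,s)\big)\check\Theta(dy).
\]
We have $\vartheta>0$, because $f$ is continuous and not identically zero, and
$\check\Theta$ charges every open set. Finally, \eqref{eq:dom} allows us to pass
to the limit in the Riemann sum over $m$. This gives \eqref{eq:near} with
$c_0=\bar t^{\,\nu-1}\int_\R\vartheta$.
\end{proof}

\section{Asymptotic behaviour in $P$}\label{sec:P}

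We now restore the component in $U$ and remove the absorption. The measures that
appear in \eqref{eq:ren} are
\[
\RR_n=\sum_{m\ge0}\PP(Y_m\in\cdot\,,\ T_m=n).
\]

\begin{theorem}\label{thm:P}
The measures $n^\nu\RR_n$ converge vaguely to a nonzero Radon measure on $P$.
Moreover,
\begin{equation}\label{eq:poly}
(1+n)^\nu\,\RR_n(\{|y|\le R\})\le CR^C,\qquad n\ge0,\ R\ge1 .
\end{equation}
\end{theorem}

\begin{proof}
If $r=0$, then $P=H$ and this is Theorem \ref{thm:near}. Assume $r\ge1$.

\textbf{Step 1:} We show that an expanding element disperses mass. Let $\eta$ be
as in Proposition \ref{prop:tilt}. We claim that, for $R\ge1$, $u',u''\in U$ and
$\alpha_i(h)\ge0$,
\begin{equation}\label{eq:disp}
\PP\big(|\log(u'h\eta h^{-1}u'')|\le e^R\big)\le Ce^{CR-\alpha_i(h)}.
\end{equation}
Let $U^j$ be the lower central series of $U$. Choose $j$ such that the weight
$\alpha_i$ occurs in $U^j/U^{j+1}$, and let $V$ be its weight space there. Then
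$V$ is a central subgroup of $U/U^{j+1}$, on which $h$ multiplies volume by at
least $e^{\alpha_i(h)}$.

Project everything to $U/U^{j+1}$, and let $E$ be the image of
$\{|\log u|\le e^R\}$. Suppose that two points of a coset of $V$ both satisfy
$u'h\eta h^{-1}u''\in E$. By centrality, their quotient belongs to
$h^{-1}(V\cap E^{-1}E)h$. This subset of $V$ has measure at most
$Ce^{CR-\alpha_i(h)}$. The projection of $\eta$ has a bounded density with
compact support, so integration over the cosets proves \eqref{eq:disp}.

\textbf{Step 2:} We discard the paths that go deep into the hole. Fix
$\bar x\in\Gamma$ with all coordinates at least $1$. Let $a\ge C_1R$ be an
integer, with $C_1$ large. Consider a path with $|Y_m|\le R$ and
$j=\tau_{a\bar x}\le m<\tau_{(a+1)\bar x}$. Then $\alpha_i(h_j)\ge a$ for some
$i$, and $j<m$ by \eqref{eq:ball}.

The factor $\eta_{j+1}$ of $g_{j+1}$ is independent of the whole walk $Z$.
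Conditioning on all the other variables, \eqref{eq:ball} and \eqref{eq:disp}
bound the probability of $|Y_m|\le R$ by $Ce^{-a/2}$. Next use \eqref{eq:bound}
with $x=(a+1)\bar x$, integrate over $|h|\le CR$, and sum over the depth. We get
\begin{equation}\label{eq:deep}
n^\nu\sum_m\PP(|Y_m|\le R,\ T_m=n,\ \tau_{a\bar x}\le m)
\le CR^D\sum_{a'\ge a}(a')^{2\beta}e^{-a'/2}.
\end{equation}
The paths with $\tau_{a\bar x}>m$ contribute at most $CR^Da^{2\beta}$. Taking
$a=\lceil C_1R\rceil$ proves \eqref{eq:poly}.

The right side of \eqref{eq:deep} does not depend on $n$ and vanishes as
$a\to\infty$. Hence it suffices to prove, for fixed $x\in\Gamma$ and
$F\in C_c(P)$, the convergence of
\[
I_n=n^\nu\sum_m\EE[F(Y_m);\ T_m=n,\ \tau_x>m],
\]
and to check that the limit is positive for some $F\ge0$. From here on,
constants may depend on $x$ and $F$.

\textbf{Step 3:} We show that the remaining paths keep away from the walls. Let
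$H_0$ be a compact neighbourhood of $e$ in $H$ that contains the projection of
the support of $F$. Define
\[
\MM_n(\mathcal A)=n^\nu\sum_{m\ge n/(2\bar t)}
\PP(\mathcal A,\ T_m=n,\ \tau_x>m,\ h_m\in H_0).
\]
The omitted values of $m$ are negligible by \eqref{eq:ld}. By Theorem
\ref{thm:near}, the total mass of $\MM_n$ has a finite positive limit.

If $j\le2m/3$, then $n-T_j\ge m-j\ge cn$. Thus, for an event $\mathcal A$ that
depends on the first $j$ steps, the Markov property and \eqref{eq:bound} give
\begin{equation}\label{eq:mark}
\MM_n(\mathcal A,\ j\le2m/3)
\le C\,\EE\big[(1+|S_j|)^\beta;\ \mathcal A,\ \tau_x>j\big].
\end{equation}
For $0\le j<m$, put $l=\min(j,m-j)$. We call $j$ \emph{bad} if
\[
\min_i\,(x+S_j)_i\le l^{1/10},\qquad\text{or}\qquad|g_{j+1}|>l^{1/20},
\qquad\text{or}\qquad|h_j|>l .
\]

Let $j\le m/2$ be large and put $j'=\lfloor4j/3\rfloor$. The last two
alternatives have probability smaller than any power of $1/j$. Suppose that
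$\tau_x>j'$ and $(x+S_j)_i\le a=j^{1/10}$. Cut the path at the integer parts of
$j/3$, $2j/3$ and $j$.
\begin{itemize}
\item The first piece survives, which has probability at most $Cj^{-\beta/2}$.
\item On the third and fourth pieces, the $i$-th coordinate never falls more
than $a$ below its value at time $j$. By the first bound of Lemma
\ref{lem:mass} for a half-line, each of these events has probability at most
$Ca/\sqrt j$.
\item Given the other pieces, the increment of that coordinate on the second
piece lies in a prescribed interval of length $a$. By the Berry--Esseen bound,
this has probability at most $Ca/\sqrt j$.
\end{itemize}
The product of these bounds is $Cj^{-\beta/2-6/5}$. Use \eqref{eq:mark} at time
$j'$, and H\"older's inequality with a high moment of $S_{j'}$. We obtain
\[
\MM_n(j\text{ is bad},\ j\le m/2)\le Cj^{-11/10}.
\]

The same bound holds for the index $m-j$. To see this, choose $x^*\in\Gamma$
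with $x^*-x-\pi(H_0)\subset\Gamma$, and read the steps backwards. The reversed
walk started at $x^*$ survives and ends in $H_0^{-1}$. Both
$x^*+\check S_j-(x+S_{m-j})$ and $|\check h_j|-|h_{m-j}|$ are bounded. Finally,
\eqref{eq:bound} holds for the reversed walk by \eqref{eq:rev}. Altogether,
\begin{equation}\label{eq:bad}
\MM_n(\text{some }j\in[L,m-L]\text{ is bad})\le CL^{-1/10}.
\end{equation}

\textbf{Step 4:} Write $Y_m=v_0\cdots v_{m-1}h_m$, with
$v_j=h_ju_{j+1}h_j^{-1}\in U$. If $j$ is not bad, Lemma \ref{lem:str} (i) and
\eqref{eq:ball} give
\[
|\log v_j|\le C(1+l)^Ce^{-l^{1/10}+Cl^{1/20}}\le C(1+l)^{-2}.
\]
By \eqref{eq:mark} and its reversed form, any fixed number of initial and final
steps is tight under $\MM_n$. Combining this with \eqref{eq:bad}, for each
$\varepsilon>0$ we find $M$ such that, for large $n$,
\begin{equation}\label{eq:good}
|\log v_j|\le M\big(1+\min(j,m-j)\big)^{-2},\qquad0\le j<m,
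\end{equation}
outside a set of $\MM_n$-measure $\varepsilon$. By \eqref{eq:prod}, $Y_m$ is
tight under $\MM_n$. Hence $\liminf I_n>0$ for some $F\ge0$.

\textbf{Step 5:} Deleting the factors $v_j$ with $L\le j<m-L$ turns $Y_m$ into
\[
Y_m^L=(g_1\cdots g_L)(\gamma_{L+1}\cdots\gamma_{m-L})(g_{m-L+1}\cdots g_m).
\]
Define $I_n^L$ as $I_n$, with $Y_m^L$ in place of $Y_m$ and with $m>2L$. By
\eqref{eq:good}, \eqref{eq:prod} and the continuity of $F$,
\begin{equation}\label{eq:cauchy}
\lim_{L\to\infty}\limsup_{n\to\infty}|I_n-I_n^L|=0 .
\end{equation}
Let primes denote an independent copy of the first $L$ steps. Then
\[
I_n^L=\EE\int_HF(Y_LhY_L')\;n^\nu Q_{n-T_L-T_L'}^{\,x+S_L}(h)\;
\mathbf 1_{\{\tau_x>L,\ \tau'_{x+S_L+\pi(h)}>L\}}\,dh .
\]
The variable $h$ ranges over $h_L^{-1}H_0(h_L')^{-1}$, whose measure is fixed.
By \eqref{eq:bound}, the integrand is at most
$C(1+T_L+T_L')^\nu(1+|S_L|)^\beta(1+|S_L'|)^\beta$. By \eqref{eq:near} and
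dominated convergence, $I_n^L$ has a limit as $n\to\infty$. By
\eqref{eq:cauchy}, so does $I_n$.
\end{proof}

\section{Asymptotic behaviour in $G$}\label{sec:G}

We can now prove Theorem \ref{thm:intro} in a more precise form.

\begin{theorem}[{\bf Local limit theorem}]\label{thm:final}
Let $G$ be a connected Lie group of class NB and let $\phi$ be admissible. The
function $\Lambda(\chi)=\lim_n\frac1n\log\int e^\chi d\mu^{*n}$, defined on the
characters of $P$, has a unique minimum point $\chi_0$. The limit
\eqref{eq:main} holds with
\[
\rho=e^{\Lambda(\chi_0)},\qquad\nu=\frac D2+\beta,
\]
and with a continuous function $\psi>0$ such that $\psi*\phi=\rho\psi$. Here $D$
is the degree of growth of $H$. The number $\beta$ is the degree of the positive
harmonic function in $\Gamma$ vanishing on $\partial\Gamma$, for the Brownian
motion with covariance matrix $\Lambda''(\chi_0)[\alpha_i,\alpha_j]$. If $r=0$,
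then $\beta=0$.
\end{theorem}

\begin{proof}
Since $G$ is connected, \eqref{eq:adm} implies that $\phi^{*n}>0$ on any given
compact set for all large $n$. Also $\rho\le1$, because $\Lambda(0)=0$.

Assume first \eqref{eq:doeb}. Let $F\in C_c(G)$ be supported in $\{|g|\le R\}$,
with $|F|\le1$ and $R\ge1$. By Proposition \ref{prop:tilt} (i),
$\rho^{-n}|A_n(F)|\le Ce^{CR-\delta n}$. By \eqref{eq:ren}, the rest of
$\rho^{-n}n^\nu\mu^{*n}(F)$ is
\[
\sum_{j+l\le n}\rho^{-j-l}\iint\Big[n^\nu\int_Pe^{-\chi_0(y)}F(pyg)\,
\RR_{n-j-l}(dy)\Big](\pr_*A_j)(dp)\,B_l(dg).
\]
For fixed $j,l,p,g$, the bracket converges by Theorem \ref{thm:P}. If
$F(pyg)\ne0$, then $|py\,\pr(g)|\le CR$. Hence, by \eqref{eq:poly}, the bracket
is bounded by
\[
Ce^{CR}(1+j+l)^\nu(1+|p|+|g|)^C\,e^{\chi_0(p)+\chi_0(g)} .
\]
Proposition \ref{prop:tilt} (i) now allows us to use dominated convergence. It
shows that $\rho^{-n}n^\nu\mu^{*n}$ converges vaguely to a measure $\mu_\infty$,
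and that
\begin{equation}\label{eq:expb}
\rho^{-n}n^\nu\mu^{*n}(\{|g|\le R\})\le Ce^{CR}.
\end{equation}
The term $j=0$, $l=1$ shows that $\mu_\infty\ne0$.

Since $\phi^{*(n+1)}(g)=\int\phi(y^{-1}g)\,\mu^{*n}(dy)$, the bounds
\eqref{eq:adm} and \eqref{eq:expb} give \eqref{eq:main} with
$\psi=\rho^{-1}\mu_\infty*\phi$. Then $\mu_\infty=\psi\,dg$, and so
$\psi*\phi=\rho\psi$. Iterating this identity shows that $\psi>0$. The
description of $\beta$ follows from Proposition \ref{prop:tilt} (ii).

For a general $\phi$, choose $N$ so large that both $\phi^{*N}$ and
$\phi^{*(N+1)}$ satisfy \eqref{eq:doeb}. They are admissible. One more
convolution changes $\int e^\chi d\mu^{*n}$ by a factor bounded above and below.
So $\Lambda$ exists, and the corresponding functions for the two powers are
$N\Lambda$ and $(N+1)\Lambda$. Thus \eqref{eq:main} and \eqref{eq:expb} hold
along the multiples of $N$ and along those of $N+1$. The common multiples show
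that the two limits are the same function $\psi$. From
$\psi*\phi^{*N}=\rho^N\psi$ and $\psi*\phi^{*(N+1)}=\rho^{N+1}\psi$ we get
$\psi*\phi=\rho\psi$. Convolving with $\phi^{*j}$, $1\le j<N$, we obtain
\eqref{eq:main} in every residue class modulo $N$.
\end{proof}

\begin{corollary}
Let $G$ be a connected Lie group of class NB. Let $\phi_t$ be the heat kernel of
$X_1^2+\dots+X_k^2+X_0$, where the fields are left-invariant and $X_1,\dots,X_k$
generate $\f g$. If $\rho,\nu,\psi$ are associated with $\phi_1$, then
$\rho^{-t}t^\nu\phi_t\to\psi$ locally uniformly as $t\to\infty$.
\end{corollary}

\begin{proof}
It is classical that $\phi_t(g)$ is jointly continuous and positive, and that
$\phi_t(g)\le Ce^{-c|g|^2}$ for $t$ in a compact subset of $(0,\infty)$. Theorem
\ref{thm:final}, applied to each $\phi_{1/N}$, gives $\psi*\phi_s=\rho^s\psi$
for rational $s>0$. By continuity this holds for all $s>0$. Now write
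$\phi_t=\phi_n*\phi_s$ with $1\le s<2$. By \eqref{eq:expb} we can pass to the
limit in $n$, uniformly in $s$.
\end{proof}

\begin{remark}\rm
In particular $\phi_t(g)/\phi_t(e)$ converges. This is the ratio limit property
conjectured by Davies \cite{Da}, which fails on general graphs \cite{Ko} and
manifolds \cite{Li}.

For the $ax+b$ group and for $SL_2(\R)$ we have $D=\beta=1$, and we recover the
exponent $3/2$ of \cite{LP97,B81}. For the universal cover of $SL_2(\R)$ we have
$D=2$ and $\nu=2$. On the product of two $ax+b$ groups, suppose that the
logarithms of the two dilations are centred and have correlation $\varsigma$.
Then $\Gamma$ is a quadrant and $\nu=1+\pi/\arccos(-\varsigma)$, which is
irrational in general.
\end{remark}

The hypothesis on the group cannot be weakened. The necessity below is a direct
consequence of Varopoulos' upper bound.

\begin{theorem}\label{thm:opt}
A connected Lie group satisfies the conclusion of Theorem \ref{thm:intro} for
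all admissible densities if and only if it is of class NB.
\end{theorem}

\begin{proof}
Sufficiency is Theorem \ref{thm:final}. Let $G$ be of class B. Take $\mu$
symmetric, with $\phi\in C_c(G)$ and $\phi(e)>0$. If \eqref{eq:main} held, then
$\rho$ would equal the number $\varrho$ of Theorem \ref{thm:var}. That theorem
would then give $n^{-\nu}\le Ce^{-cn^{1/3}}$, which is false for large $n$.
\end{proof}

\appendix

\section{Structure of the group $P$}\label{app:alg}

\begin{proof}[Proof of Lemma \ref{lem:str}]
\textbf{Step 1:} The image under $\Ad_G$ of a Levi subgroup is a linear
semisimple group, so its centre is finite. Therefore $\Ad_G(P)$ is the product
of the analytic group of $\ad\f r$ and a compact group that centralizes $\f a$
and normalizes $\f n$. In particular, $P^0\,\mathrm Z(G)$ has finite index in
$P$, where $\mathrm Z(G)$ is the centre.

The ideal $\f i=[\f g,\f q]+\f n$ of $\f r$ is $P$-invariant and acts
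nilpotently on $\f g$. Moreover, $P$ acts trivially on $\f r/\f i$. On an
irreducible subquotient of the $P$-module $\f p$, the ideal $\f i$ acts by zero,
by Engel's theorem. So the action of $\f r$ commutes with that of $P$, and by
Schur's lemma it is by real or complex scalars. Hence $P$ acts there by
similarities of ratio $e^\alpha$, for a character $\alpha$ that we call a
weight. The weights are determined by their differentials on $\f r$, and the
nonzero ones $\alpha_1,\dots,\alpha_r$ correspond to the nonzero real parts of
the roots of $\f r$. By the NB condition, there is $X\in\f r$ with
$d\alpha_i(X)<0$ for all $i$.

\textbf{Step 2:} Let $\f p=\f u\oplus\f h$, where $\f u$ and $\f h$ are the sums
of the generalized eigenspaces of $\ad X$ with negative and zero real part. Then
$\f u$ is a nilpotent ideal and $\f h$ is a subalgebra containing $X$. All the
weights on $\f p/\f u$ vanish at $X$, so they are zero. For $p\in P$, the space
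$\Ad(p)\f u$ is contracted by $\exp(\Ad(p)X)$, whose eigenvalues on $\f p/\f u$
have modulus one. Hence $\f u$ is $P$-invariant.

The map $\ad$ is injective on $\f u$ and takes nilpotent values. So
$Y\mapsto e^{\ad Y}$ is injective and proper on $\f u$. It follows that
$U=\exp\f u$ is closed, normal and simply connected. Characters vanish on $U$,
because conjugation by $\exp X$ contracts it.

\textbf{Step 3:} Let $H$ be the normalizer of $\f h$ in $P$. Since $\ad X$ is
invertible on $\f u$, induction along the central series gives
$\Ad(U)X=X+\f u$. So any subalgebra complementary to $\f u$ has a $U$-conjugate
that contains $X$. That conjugate is $\ad X$-invariant, and hence equals $\f h$.
Applying this to $\Ad(p)\f h$ we get $P=UH$. If $u\in U\cap H$, then
$\Ad(u)X-X\in\f u\cap\f h=0$. Thus $u$ commutes with $\exp X$, and so $u=e$.

The group $H\simeq P/U$ is compactly generated, since $P$ is cocompact in $G$.
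The eigenvalues of $\ad\f h$ on $\f h$ are imaginary, so $H^0$ has polynomial
growth \cite{Gu}. The subgroup $H^0\,\mathrm Z(G)$ has finite index in $H$ and
is a quotient of some $H^0\times\Z^k$. Hence $H$ has polynomial growth. Since
$\pi$ vanishes on $\mathrm Z(G)$, we also get $\pi(H)=\pi(H^0)$. The point
$\pi(\exp X)$ belongs to $\Gamma$, and (ii) is proved.

\textbf{Step 4:} Take $Y\in\f h$ such that the numbers $d\alpha_i(Y)$ are
distinct. The hyperbolic part of $\ad Y$ is a derivation of $\f p$ that vanishes
on $\f h$, so it commutes with $\ad\f h$. Its eigenspace $\f u_i\subset\f u$ for
$d\alpha_i(Y)$ is thus the largest $H^0$-invariant subspace whose only weight is
$\alpha_i$. This description shows that $\f u_i$ is $H$-invariant. On $\f u_i$,
the representation $e^{-\alpha_i}\Ad$ of $H$ is block triangular with orthogonal
diagonal blocks. A product of $n$ bounded matrices of this form has norm
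$O(n^{\dim\f u})$, which proves (i).
\end{proof}

\section{Quoted results}

\begin{theorem}[Losert \cite{Lo}]\label{thm:los}
A compactly generated locally compact group of polynomial growth admits a
continuous proper homomorphism with cocompact image into a group $\NN\rtimes K$.
Here $\NN$ is a simply connected nilpotent Lie group and $K$ is a compact group
of automorphisms of $\NN$.
\end{theorem}

\begin{theorem}[{\cite[Chapter VII]{VSC}}]\label{thm:vsc}
Let a unimodular group be generated by a compact symmetric neighbourhood $O$ of
$e$, and suppose that $O^n$ has volume at least $cn^d$. If $q$ is a bounded
probability density with $q\ge c$ on $O^2$, then
$\|q^{*m}\|_\infty\le Cm^{-d/2}$.
\end{theorem}

Symmetry of $q$ is not needed here. Indeed, $\|F\|_2^2-\|F*q\|_2^2$ dominates
$c\int_O\|F(\cdot\,z)-F\|_2^2\,dz$, and the same holds for the adjoint.

\begin{theorem}[Denisov and Wachtel \cite{DW15,DW19}]\label{thm:dw}
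Let $S_m$ be a centred random walk in $\R^d$ with identity covariance and finite
moments of all orders. Assume that the support of $S_1$ contains a neighbourhood
of $0$. Let $\Gamma\ne\R^d$ be a nonempty open convex cone, and let $w$ be its
positive harmonic function with zero boundary values, homogeneous of degree
$\beta$. There is a function $\Phi:\Gamma\to(0,\infty)$, harmonic for the
absorbed walk, such that for every $x\in\Gamma$
\[
m^{\beta/2}\,\PP\Big(\frac{x+S_m}{\sqrt m}\in dy,\ \tau_x>m\Big)
\longrightarrow\Phi(x)\,w(y)e^{-|y|^2/2}\mathbf 1_\Gamma(y)\,dy
\]
weakly as finite measures. (The case $d=1$ is classical.)
\end{theorem}

\begin{theorem}[Varopoulos \cite{V96,V21}]\label{thm:var}
Let $G$ be a connected Lie group of class B. Let $\mu$ be a symmetric
probability with a continuous, compactly supported density that is positive at
$e$. For a compact neighbourhood $O$ of $e$, let
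$\varrho=\lim_n\mu^{*2n}(O)^{1/2n}$ be the spectral radius. Then
$\mu^{*n}(O)\le C\varrho^ne^{-cn^{1/3}}$.
\end{theorem}

\end{document}
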